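\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{ass}{Assumption}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pn}{\mathbb P_n}
\newcommand{\di}{\mathrm d}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\OP}{O_{\mathsf P}}
\newcommand{\oP}{o_{\mathsf P}}

\title{Exact Wasserstein asymptotics for maximum likelihood\\ in multivariate deconvolution models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nonparametric maximum likelihood estimator $\hat\mu_n$ of a distribution $\mu_0$ on $\R^d$ that is observed through additive noise of known law. The noise is ordinary smooth of the same order $\beta>d$ in all directions, as is the Laplace density proportional to $e^{-|x|}$. We determine the exact first-order behaviour of the estimator in every dimension. If $\mu_0$ has an almost everywhere continuous density $m$ and finite moments, and $f_0$ is the density of the data, then for every $1\le p<\beta$
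\[
n^{p/(2\beta+d)}\,W_p^p(\hat\mu_n,\mu_0)\longrightarrow \mathsf c_p\int m\,(f_0/m^2)^{p/(2\beta+d)}
\]
in probability. The constant $\mathsf c_p\in(0,\infty)$ depends on the noise only through the leading term of its characteristic function, and not on $\mu_0$. The rate is the minimax one. The formula rests on a local limit theorem: magnified around a point, $\hat\mu_n$ converges in law to a universal stationary random measure, the unique solution of an obstacle problem of order $2\beta$ driven by white noise. The main tool is a local inversion inequality, which uses the likelihood equations to carry a global bound for the direct problem down to the finest scale that the data resolve.
\end{abstract}

\section{Introduction}\label{sec:intro}

In a multivariate deconvolution model the data are independent random vectors
\begin{equation}\label{model}
Y_i=X_i+\varepsilon_i\in\R^d,\qquad i=1,\dots,n.
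\end{equation}
The signals $X_i$ have an unknown law $\mu_0$. The errors $\varepsilon_i$ are independent of the signals and have a known density $k$. The observations therefore have density $f_0=k*\mu_0$, and the aim is to recover $\mu_0$. The classical likelihood solution is the nonparametric maximum likelihood estimator (NPMLE) of Kiefer and Wolfowitz \cite{KW,Lindsay},
\begin{equation}\label{npmle}
\hat\mu_n\in\arg\max_{\mu}\sum_{i=1}^n\log (k*\mu)(Y_i),
\end{equation}
where $\mu$ ranges over all probability measures on $\R^d$. It needs neither a bandwidth nor a prior. Since it is typically discrete, its error is naturally measured by the Wasserstein distances
\[
W_p(\mu,\mu')=\Big(\inf_\pi\int|x-y|^p\,\pi(\di x,\di y)\Big)^{1/p},\qquad p\ge1,
\]
where $\pi$ ranges over the couplings of $\mu$ and $\mu'$.

Wasserstein rates for kernel and minimum distance estimators were obtained in \cite{CCDM,DM,DFM}, and posterior contraction rates in \cite{Nguyen,GvdV,Scr18}. Rousseau and Scricciolo \cite{RS} sharpened the inversion inequalities that turn a bound on $\|k*\mu-f_0\|_1$ into a bound on $W_1(\mu,\mu_0)$. For Laplace noise on the line, they deduced that a Dirichlet mixture of normals contracts at the minimax rate $n^{-1/5}$, up to a logarithm, and adapts to smoothness. Their multivariate analysis, like the recent one in \cite{Scr26}, concerns errors with independent coordinates, and they leave dependent coordinates as an open problem.

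Less is known about the NPMLE. For Laplace noise on the line, \cite{Scr18} gives the rates $n^{-3/8}$ in Hellinger distance and $n^{-1/8}$ in $W_1$, up to logarithms, and \cite{XJR} gives $W_1$ bounds that track the scale of the noise. For multivariate Gaussian noise there are logarithmic Wasserstein bounds \cite{SGS}. These are upper bounds. A global inversion inequality treats the estimator as an arbitrary element of a Hellinger ball, so it cannot say how large the error really is, where it is located, or what its law is.

Published pointwise limit laws for the NPMLE in model \eqref{model} concern $d=1$ and error densities with jumps, such as the exponential and the uniform; see \cite{GW,Jongbloed,GJ} for results and conjectures. They are related to the theory of monotone, convex and multiply monotone density estimation \cite{GHL,GJW,BW}. That theory works on the intervals between consecutive support points of the estimator, a device with no counterpart in higher dimension.

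In this paper we obtain the exact first-order asymptotics of the NPMLE in every dimension. We assume that $1/\hat k(t)$ behaves at infinity like a nonvanishing homogeneous function $\lambda(t)$ of degree $\beta>d$. Up to its endpoint, this is the whole range of $\beta$ in which the likelihood is bounded. If $\mu_0$ has density $m$, our main result states that
\begin{equation}\label{intro:main}
n^{p/(2\beta+d)}\,W_p^p(\hat\mu_n,\mu_0)\longrightarrow
\mathsf c_p\int_{\R^d} m^{1-2p/(2\beta+d)}f_0^{\,p/(2\beta+d)},\qquad 1\le p<\beta,
\end{equation}
in probability, with a constant $\mathsf c_p$ that does not depend on $\mu_0$. For the Laplace density on the line this reads $n^{1/5}W_1\to\mathsf c_1\int m^{3/5}f_0^{1/5}$. For the planar Laplace density used to protect location data \cite{Andres}, it reads $n^{1/4}W_2^2\to\mathsf c_2\int m^{1/2}f_0^{1/4}$. Without noise the NPMLE is the empirical measure, so \eqref{intro:main} is the analogue for deconvolution of the limit theorems for random matching \cite{DSS,AST,GT}.

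The starting point is that the likelihood equations form an obstacle problem of order $2\beta$. This problem is nonlocal in general and has no maximum principle, but it satisfies an energy inequality that can be iterated from large scales to small ones. The pattern of iteration is borrowed from large-scale regularity theory in homogenization and optimal transport \cite{AKM,GHO}. To pass from local limits to the Wasserstein loss, we use the mean cost of stationary couplings of Huesmann and Sturm \cite{HS}, random recentring in the manner of Sandier and Serfaty \cite{SS}, and the comparison of $W_p$ with a negative Sobolev norm \cite{Peyre,AST,GT}.

\smallskip\noindent Our results are the following.
\begin{itemize}
\item A local inversion inequality bounds the error of any solution of the likelihood equations at all scales around a given point (Theorem \ref{thm:inv}).
\item After magnification by a factor of order $n^{1/(2\beta+d)}$, the NPMLE converges in law to a universal stationary random measure, with independent limits at distinct points (Theorem \ref{thm:local}). For $d=1$ this yields the limit law of its distribution function (Corollary \ref{cor:cdf}).
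\item The Wasserstein loss obeys \eqref{intro:main} (Theorem \ref{thm:main}). It can be estimated from the data with vanishing relative error (Corollary \ref{cor:loss}). The rate is minimax, with no logarithmic factor.
\end{itemize}

Section \ref{sec:setup} fixes the notation. Section \ref{sec:inv} contains the assumptions and the local inversion inequality. Section \ref{sec:local} applies it to the NPMLE, and Section \ref{sec:W} treats the Wasserstein loss. The main proofs are in Section \ref{sec:proofs}, open questions in Section \ref{sec:final}, and auxiliary lemmas in the appendices.

\section{Set-up and notation}\label{sec:setup}

Let $P_0$ be the law of $Y_1$ and $\Pn$ the empirical measure of the sample. Under our assumptions $k$ is positive, continuous and vanishes at infinity. A maximizer in \eqref{npmle} then exists, by vague compactness of the subprobability measures. We let $\hat\mu_n$ be any measurable choice of maximizer and put
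\[
f_n=k*\hat\mu_n,\qquad U_n(x)=1-\frac1n\sum_{i=1}^n\frac{k(Y_i-x)}{f_n(Y_i)}.
\]
Differentiating the likelihood in the direction of a point mass gives the first of the \emph{likelihood equations}
\begin{equation}\label{kkt}
U_n\ge0\ \text{ on }\R^d,\qquad \int U_n\,\di\hat\mu_n=0.
\end{equation}
The second follows from the definition. In particular, $U_n$ vanishes on the support of $\hat\mu_n$.

We use $W_p$ for any two finite measures of equal mass. Couplings can be added, see \cite[Theorem 4.8]{Villani}, and common mass can be left in place. Hence
\begin{equation}\label{Wfacts}
W_p^p\Big(\int\alpha_x\,\di x,\int\alpha'_x\,\di x\Big)\le\int W_p^p(\alpha_x,\alpha_x')\,\di x,
\qquad
W_p(\alpha,\alpha')\le W_p\big((\alpha-\alpha')^+,(\alpha-\alpha')^-\big).
\end{equation}

We write $\jb x=(1+|x|^2)^{1/2}$, $B(x,R)$ for an open ball, $B_R=B(0,R)$, and $\Leb$ or $|\cdot|$ for Lebesgue measure. The Fourier transform of a function is $\hat\psi(t)=\int e^{it\cdot x}\psi(x)\,\di x$. The $L^2$-Sobolev space of order $s$ is $H^s$, its homogeneous seminorm is $\|\cdot\|_{\dot H^s}$, and $\jb{\cdot,\cdot}$ is the duality pairing. Radon measures carry the vague topology. A \emph{dyadic} number is one of $1,2,4,\dots$

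Two functions are fixed throughout. The first is an even cutoff $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and we put $\chi_R=\chi(\cdot/R)$. The second is the probability density $K(x)\propto\exp\{-1/(1-|x|^2)\}1_{B_1}(x)$, and we put $K_\ell=\ell^{-d}K(\cdot/\ell)$. For an operator $L$, the commutator with a function $\psi$ is $[L,\psi]v=L(\psi v)-\psi Lv$.

\section{Local inversion inequality between the direct and inverse problems}\label{sec:inv}

\subsection{Assumptions}

\noindent\emph{Error assumptions}

\begin{ass}\label{ass:k}
The density $k$ is continuous and positive, and $\hat k$ has no zeros. There is $\beta>d$ such that, for every multi-index $\alpha$:
\begin{itemize}
\item[(a)] the function $r=1/\hat k$ is smooth, $|\partial^\alpha r(t)|\le C_\alpha\jb t^{\beta-|\alpha|}$, and $h^\beta r(t/h)\to\lambda(t)\neq0$ as $h\downarrow0$, for every $t\ne0$;
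\item[(b)] $|\partial^\alpha k(x)|\le C_\alpha k(x)$ for $|x|\ge1$.
\end{itemize}
\end{ass}

By (a), $\lambda$ is homogeneous of degree $\beta$ and $|\partial^\alpha\hat k(t)|\lesssim\jb t^{-\beta-|\alpha|}$; see Lemma \ref{lem:op}(i). Thus $k$ is smooth off the origin, decays faster than any power, and lies in $H^t$ for every $t<\beta-d/2$. By (b) and positivity,
\begin{equation}\label{harnack}
k(x+z)\le C_A\,k(x)\qquad\text{for all }x\in\R^d,\ |z|\le A.
\end{equation}
The following errors satisfy the assumption.
\begin{itemize}
\item The Laplace density $k(x)\propto e^{-|x|}$ on $\R^d$, for which $\hat k=\jb t^{-d-1}$ and $\beta=d+1$.
\item The generalized Laplace, or variance-gamma, laws with $\hat k(t)=(1+t^\top\Sigma t-i\,c\cdot t)^{-\beta/2}$. Here $\Sigma$ is positive definite, $c\in\R^d$, and $\beta>d$ is any real number.
\item For $d=1$, the difference of two independent gamma variables whose shape parameters add up to $\beta>1$.
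\end{itemize}
If (a) held with $\beta<d$, then $k$, and with it the likelihood, would be unbounded. Indeed, for a suitable $\psi$ with $\hat\psi$ supported in an annulus, $\int k(x)\psi(x/h)\,\di x$ has exact order $h^\beta$, whereas it is $O(h^d)$ for bounded $k$.

\medskip\noindent\emph{Assumptions on the mixing distribution}

\begin{ass}\label{ass:mu}
All moments of $\mu_0$ are finite.
\end{ass}

Both assumptions are in force for the rest of the paper. We call $x$ a \emph{regular point} if, on a neighbourhood of $x$, $\mu_0$ has a density $m$ that is continuous and positive at $x$. We put
\begin{equation}\label{scales}
\gamma=\frac1{2\beta+d},\qquad h_n=n^{-\gamma},\qquad\epsilon_n=h_n^\beta,\qquad
\rho(x)=\Big(\frac{f_0(x)}{m(x)^2}\Big)^{\gamma}.
\end{equation}
The scale at which the data resolve $\mu_0$ near a regular point $x$ will turn out to be $\rho(x)h_n$.

\subsection{Local inversion inequality}

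For $0<h\le1$, let $L_h$ be the Fourier multiplier with symbol $\lambda_h(t)=h^\beta r(t/h)$. Let $L_0$ have symbol $\lambda_0=\lambda$. The adjoint $L_h^*$ has the conjugate symbol. Thus $L_1(k*\mu)=\mu$, and $L_h$ is the same inversion seen at scale $h$. We fix exponents
\[
s=\beta/2,\qquad d<a<\beta.
\]
Since $s>d/2$, elements of $H^s$ are continuous and finite measures belong to $H^{-s}$.

In the application of the next theorem, $\nu$, $\nu_0$, $e$ and $u$ are magnified versions of $\hat\mu_n$, $\mu_0$, $f_n-f_0$ and $U_n$, and $\zeta$ contains the sampling noise. The theorem itself is deterministic.

\begin{thm}\label{thm:inv}
Let $0<h\le1$, $1\le T\le1/h$ and $\Lambda\ge1$. Let $e,u\in H^s$ be real with $u\ge0$, and let $\nu,\nu_0$ be finite nonnegative measures. Suppose that, for a function $b$ and a distribution $\zeta$ on $B_T$,
\begin{equation}\label{system}
L_he=\nu-\nu_0\ \text{ on }\R^d,\qquad L_h^*u=be+\zeta\ \text{ on }B_T,\qquad\int u\,\di\nu=0.
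\end{equation}
Suppose that $\nu_0$ has a density on $B_T$, that this density and $b$ take values in $[1/2,2]$ there, and that
\begin{equation}\label{input}
\int_{\R^d}(e^2+u)\le\Lambda T^a,\qquad\|\chi_R\zeta\|_{H^{-s}}^2\le\Lambda R^a\quad\text{for dyadic }R\le T/2.
\end{equation}
Then there is a constant $C_\Lambda$, depending only on $\Lambda$, $k$ and $a$, such that
\begin{align}
\int_{B_R}(e^2+u)&\le C_\Lambda R^a&&\text{for all }R\ge1,\label{out1}\\
\|\chi_Re\|_{H^s}+\|\chi_Ru\|_{H^s}&\le C_\Lambda R^a&&\text{for dyadic }R\le T/64,\label{out2}\\
\Big|\int\psi(z/R)\,(\nu-\nu_0)(\di z)\Big|&\le C_\psi C_\Lambda R^{(a+d)/2-\beta}&&\text{for }\psi\in C_c^\infty,\ 1\le R\le1/h.\label{out3}
\end{align}
\end{thm}

\begin{rmk}
The first bound in \eqref{input} is what a Hellinger rate provides. It allows the whole of $\int e^2$, which may be as large as $T^a$, to sit in the unit ball. The theorem shows that \eqref{system} forbids this: the bounds for $R=1$ do not depend on $T$ or $h$.
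\end{rmk}

\begin{rmk}
The positivity of $u$ and $\nu_0$ drives the proof. Testing the first equation against $\chi_Ru$ controls $\int\chi_Ru$ in addition to $\int\chi_Re^2$. This $L^1$ bound makes the low frequencies of $u$ small, and so makes the errors caused by the cutoff negligible.
\end{rmk}

\section{Application to maximum likelihood: the local limit}\label{sec:local}

\subsection{Rate of convergence in the direct problem}

Theorem \ref{thm:inv} requires global bounds on both $f_n-f_0$ and $U_n$. Put $w_n=f_0/f_n$.

\begin{prop}\label{prop:direct}
We have
\begin{equation}\label{direct}
\int\frac{(f_n-f_0)^2}{f_n+f_0}+\int U_n\,\di\mu_0+\Pn\frac{(1-w_n)^2}{1+w_n}=\OP(\epsilon_n^2).
\end{equation}
Consequently $\|\sqrt{f_n}-\sqrt{f_0}\|_2$, $\|f_n-f_0\|_1$, $\|f_n-f_0\|_2$ and $\Pn|1-w_n|$ are $\OP(\epsilon_n)$. For every $\delta>0$, the measure $\hat\mu_n$ is supported in $B_{n^\delta}$ with probability tending to one.
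\end{prop}

\subsection{The limit measure}

Let $\mathbb W$ be white noise on $\R^d$, and define $\mathcal N=L_0\mathbb W$ by $\jb{\mathcal N,\psi}=\jb{\mathbb W,L_0^*\psi}$. This is the centred Gaussian random distribution with
\[
\E\jb{\mathcal N,\psi}^2=(2\pi)^{-d}\int|\lambda|^2|\hat\psi|^2.
\]
Let $\mathcal A=L_0L_0^*$, the multiplier with symbol $|\lambda|^2$. We look for a Radon measure $\nu$ and a continuous function $u$ such that
\begin{equation}\label{limit}
\nu=\Leb+\mathcal N+\mathcal Au,\qquad\nu\ge0,\qquad u\ge0,\qquad\int u\,\di\nu=0,\qquad\int u^2\jb z^{-2\beta}\di z<\infty.
\end{equation}
The equation is meant in the sense of distributions. The last condition makes $\mathcal Au$ well defined, because $|\mathcal A\psi(z)|\lesssim\jb z^{-d-2\beta}$ for $\psi\in C_c^\infty$. Informally, $\nu$ is the nonnegative measure closest to $\Leb+\mathcal N$.

At a regular point $x$, define the magnified estimator by
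\begin{equation}\label{magnify}
\nu_{n,x}(B)=\frac{\hat\mu_n(x+hB)}{m(x)h^d},\qquad h=\rho(x)h_n.
\end{equation}

\begin{thm}\label{thm:local}
\begin{itemize}
\item[(i)] Almost surely, problem \eqref{limit} has a solution, and all solutions have the same $\nu$. The random measure $\nu$ is stationary and ergodic, and its law is invariant under $z\mapsto-z$. This law depends only on the function $|\lambda|$. Almost surely $\nu\ne\Leb$ and
\begin{equation}\label{rigid}
\int\psi(z/R)\,(\nu-\Leb)(\di z)=O(R^{(a+d)/2-\beta})\qquad\text{as }R\to\infty,\ \text{ for all }\psi\in C_c^\infty.
\end{equation}
\item[(ii)] If $x_1,\dots,x_l$ are distinct regular points, then $(\nu_{n,x_1},\dots,\nu_{n,x_l})$ converges in law to a vector of independent copies of $\nu$.
\end{itemize}
\end{thm}

\begin{rmk}
The exponent in \eqref{rigid} is negative. The unnormalized fluctuations of smooth linear statistics of $\nu$ therefore tend to zero, whereas for a Poisson process they grow like $R^{d/2}$. For $d=1$ and $\beta=2$, problem \eqref{limit} is a differentiated form of the conditions that define the invelope process of \cite{GJW}.
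\end{rmk}

On the line, let $F_n$ and $F_0$ be the distribution functions of $\hat\mu_n$ and $\mu_0$, and put $\bar K(z)=\int_z^\infty K$. By \eqref{rigid} with $\psi=\bar K-\bar K(\cdot/2)$, the limit
\[
Z=\lim_{j\to\infty}\int\{1_{z\le0}-\bar K(2^{-j}z)\}\,(\nu-\Leb)(\di z)
\]
exists almost surely.

\begin{cor}\label{cor:cdf}
If $d=1$ and $x$ is a regular point, then
\[
n^{1/(2\beta+1)}\{F_n(x)-F_0(x)\}\longrightarrow\{m(x)^{2\beta-1}f_0(x)\}^{1/(2\beta+1)}Z\qquad\text{in law.}
\]
\end{cor}

\section{Exact $W_p$-asymptotics in any dimension and a lower bound}\label{sec:W}

\subsection{Exact asymptotics of the loss}

A \emph{stationary coupling} is a random measure $\pi$ on $\R^d\times\R^d$ with three properties: its first marginal is distributed as $\nu$, its second marginal is $\Leb$, and its law is invariant under the shifts $(z,y)\mapsto(z+c,y+c)$. Following \cite{HS}, define the least mean cost per unit volume,
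\begin{equation}\label{cp}
\mathsf c_p=\inf_\pi\ \E\int_{\R^d\times(0,1)^d}|z-y|^p\,\pi(\di z,\di y).
\end{equation}
It depends only on $p$ and $|\lambda|$.

\begin{thm}\label{thm:main}
Let $1\le p<\beta$. Then $0<\mathsf c_p<\infty$ and $W_p(\hat\mu_n,\mu_0)=\OP(n^{-\gamma})$. If, in addition, $\mu_0$ has a density $m$ that is continuous almost everywhere, then
\begin{equation}\label{main}
n^{p\gamma}\,W_p^p(\hat\mu_n,\mu_0)\longrightarrow\mathsf c_p\int_{\R^d}m^{1-2p\gamma}f_0^{\,p\gamma}\qquad\text{in probability.}
\end{equation}
\end{thm}

The integrand equals $m\rho^p$. Since $2p\gamma<1$, H\"older's inequality bounds the integral by $(\int\sqrt{f_0})^{2p\gamma}$, which is finite because $f_0$ has all moments. The density $m$ may be unbounded, may vanish or jump, and may have a disconnected support.

\begin{rmk}
The limit is positive however smooth $m$ is, so the NPMLE gains nothing from smoothness. For Laplace noise on the line, under the smoothness conditions of order $\alpha>0$ in \cite{RS}, the posterior studied there contracts at the rate $n^{-(\alpha+1)/(2\alpha+5)}$, up to a logarithm. By Theorem \ref{thm:main}, it beats maximum likelihood by a power of $n$ at every such $\mu_0$. Moreover, the $W_1$ distance between a posterior draw and the NPMLE also satisfies \eqref{main}. For that prior, this gives the exact speed of the merging of the two methods, a question considered in \cite{Scr18}.
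\end{rmk}

\begin{rmk}
The multivariate part of \cite{RS} proceeds through one-dimensional projections. We use none of its statements, because $W_1$ is not in general bounded by a multiple of its max-sliced version. For the empirical measure of a uniform sample from a cube in dimension $d\ge3$, the two distances have orders $n^{-1/d}$ and $n^{-1/2}$.
\end{rmk}

\begin{cor}\label{cor:loss}
Under the conditions of \eqref{main}, let $\ell_n\to0$ with $\ell_n/h_n\to\infty$, and put
\[
\hat R_n=n^{-\gamma}\Big(\mathsf c_p\int(K_{\ell_n}*\hat\mu_n)^{1-2p\gamma}f_n^{\,p\gamma}\Big)^{1/p}.
\]
Then $W_p(\hat\mu_n,\mu_0)/\hat R_n\to1$ in probability.
\end{cor}

Thus, for each such $\mu_0$, the $W_p$-ball around $\hat\mu_n$ of radius $c\hat R_n$ contains $\mu_0$ with probability tending to one if $c>1$, and to zero if $c<1$.

\subsection{Lower bound}

The proof of $W_p(\hat\mu_n,\mu_0)=\OP(n^{-\gamma})$ uses $\mu_0$ only through bounds on its moments. It is therefore uniform over the laws on a fixed cube. For completeness we record the standard argument showing that no estimator has a better rate on that class.

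\begin{prop}\label{prop:lower}
There is $c>0$ such that, for all large $n$ and every estimator $\tilde\mu_n$, some law $\mu_0$ on $[0,1]^d$ satisfies $\mathsf P\{W_1(\tilde\mu_n,\mu_0)\ge cn^{-\gamma}\}\ge c$.
\end{prop}

\begin{proof}
Take an integer $N\ge\beta/2$ and $\psi=\Delta^N\psi_0\ne0$, with $\psi_0\in C_c^\infty((0,1)^d)$ and $|\psi|\le1/2$. For $1/\ell\in\mathbb N$, consider the densities $m_\vartheta=1_{[0,1]^d}+\sum_j\vartheta_j\psi(\cdot/\ell-j)$, where $j\in\{0,\dots,1/\ell-1\}^d$ and $\vartheta_j\in\{0,1\}$. Testing against the Lipschitz function $\ell(m_\vartheta-m_{\vartheta'})$ gives $W_1(m_\vartheta,m_{\vartheta'})\gtrsim\ell^{d+1}\sum_j|\vartheta_j-\vartheta_j'|$.

The difference $m_\vartheta-m_0$ is bounded, and it equals $\ell^{2N}\Delta^NG$ for a bounded $G$ supported in the cube. Using the first fact for $|t|>1/\ell$ and the second for $|t|\le1/\ell$, we get $\|k*(m_\vartheta-m_0)\|_2\lesssim\ell^\beta$. Outside a fixed ball, Assumption \ref{ass:k}(b) gives $|k*(m_\vartheta-m_0)|\lesssim\ell^{2N}k$. Also $k*m_0\gtrsim k$ by \eqref{harnack}. The Kullback--Leibler divergence between the laws of the samples is thus $O(n\ell^{2\beta})$. Take $\ell$ to be a small multiple of $h_n$, and apply the Varshamov--Gilbert bound and Theorem 2.5 of \cite{Tsybakov}.
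\end{proof}

\section{Proofs}\label{sec:proofs}

The properties of the operators $L_h$ used below are collected in Lemma \ref{lem:op}.

\subsection{Proof of Theorem \ref{thm:inv}}

Put $E(R)=\int_{B_R}(e^2+u)$. Fix a dyadic $R\le T/64$ and a number $M\ge\Lambda$, and suppose that
\begin{equation}\label{hyp}
E(R')\le MR'^{\,a}\qquad\text{for all dyadic }R'\ge2R.
\end{equation}
Write
\[
\mathcal E=MR^a,\qquad\theta=\mathcal E^{1/2}R^{-\beta-d/2}.
\]
Implicit constants below do not depend on $M,\Lambda,R,T$ or $h$. Summing over dyadic shells, and then using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{shells}
\int\jb{z/R}^{-d-\beta}(e^2+u)\lesssim\mathcal E,\qquad
\int\jb{z/R}^{-d-\beta}|e|\lesssim R^{d/2}\mathcal E^{1/2}.
\end{equation}

\smallskip\noindent$\bullet$ \emph{Regularity of $e$.}
Let $\bar e=\jb\cdot^{-d-\beta}*|e|$. Since $\jb\cdot^{-d-\beta}*1_{B_{10R}}\lesssim\jb{\cdot/R}^{-d-\beta}$, Jensen's inequality and \eqref{shells} give $\int_{B_{10R}}\bar e^2\lesssim\mathcal E$. For $y\in B_{10R}$, the positivity of $\nu$ and Lemma \ref{lem:op}(iii) give
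\[
\nu(B(y,1))\le\int\chi(\cdot-y)\,\di\nu_0+\jb{e,L_h^*\chi(\cdot-y)}\lesssim1+\bar e(y).
\]
The inverse Fourier transform of $\jb t^{-2s}$ is bounded and decays exponentially. Hence every finite signed measure $\sigma$ satisfies $\|\sigma\|_{H^{-s}}^2\lesssim\int|\sigma|(B(y,1))^2\,\di y$. For $\sigma=1_{B_{9R}}(\nu-\nu_0)$ this gives $\|\sigma\|_{H^{-s}}^2\lesssim R^d+\mathcal E\lesssim\mathcal E$.

By Lemma \ref{lem:op}(iv) with $S=1$, we have $e=\varphi*e+\omega*\sigma$ on $B_{8R}$. Each derivative of $\varphi*e$ is $O(\bar e)$, and convolution with $\omega$ maps $H^{-s}$ into $H^s$. Therefore
\begin{equation}\label{ereg}
\|\chi_{4R}e\|_{H^s}\lesssim\mathcal E^{1/2}.
\end{equation}

\smallskip\noindent$\bullet$ \emph{Regularity of $u$.}
Let $\varpi(t)=(R^{-1}+|t|)^\beta\jb t^{-s}$ and $\|v\|_{\varpi}=\|\varpi\hat v\|_2$. Since $\varpi(t)\lesssim\varpi(t')\jb{R(t-t')}^{\beta+s}$, multiplication by $\chi_{4R}$ is bounded in this norm, uniformly in $R$. Put $u_1=\chi_{4R}u$. Lemma \ref{lem:op}(iv), applied to $L_h^*$ with $S=R$, gives
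\[
u_1=\chi_{4R}\,(\varphi*u)+\chi_{4R}\,\big(\omega*\{\chi_{16R}(be+\zeta)\}\big).
\]
By \eqref{shells}, the derivatives of order $j$ of the first term are $O(R^{-d-j}\mathcal E)$. This term is supported in $B_{8R}$, so its norm $\|\cdot\|_\varpi$ is $O(R^{-\beta-d/2}\mathcal E)$. The norm of the second term is at most a multiple of $\|\chi_{16R}(be+\zeta)\|_{H^{-s}}\lesssim\mathcal E^{1/2}$. Thus
\begin{equation}\label{ureg}
\|u_1\|_\varpi\lesssim(1+\theta)\mathcal E^{1/2},\qquad\|u_1\|_1\lesssim\mathcal E.
\end{equation}

\smallskip\noindent$\bullet$ \emph{Control of the commutator.}
Suppose that $\theta\le1$. Since $h\le1/R$ and $\beta>1$, Lemma \ref{lem:op}(i) gives
\[
|\lambda_h(t)-\lambda_h(t')|\lesssim R^{-1}(R^{-1}+|t'|)^{\beta-1}\jb{R(t-t')}^\beta.
\]
The Fourier transform of $[L_h^*,\chi_R]u_1$ is
\[
(2\pi)^{-d}\int\widehat{\chi_R}(t-t')\,\{\bar\lambda_h(t)-\bar\lambda_h(t')\}\,\hat u_1(t')\,\di t'.
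\]
Young's inequality therefore bounds $\|[L_h^*,\chi_R]u_1\|_{H^{-s}}$ by a multiple of $\|(1+R|t|)^{-1}\varpi\hat u_1\|_2$. Split this norm at $|t|=A/R$, where $A\ge1$, and use $|\hat u_1|\le\|u_1\|_1$ on the low frequencies. This gives
\[
\|[L_h^*,\chi_R]u_1\|_{H^{-s}}\lesssim A^{-1}\|u_1\|_\varpi+A^{\beta-1+d/2}R^{-\beta-d/2}\|u_1\|_1
\lesssim(A^{-1}+A^{\beta-1+d/2}\theta)\,\mathcal E^{1/2}.
\]
With $A=\theta^{-2\gamma}$ the right side equals $2\theta^{2\gamma}\mathcal E^{1/2}$. Now decompose
\begin{align*}
\jb{e,[L_h^*,\chi_R]u}={}&\jb{\chi_{4R}e,[L_h^*,\chi_R]u_1}\\
&+\jb{(1-\chi_{4R})e,L_h^*(\chi_Ru)}-\jb{\chi_Re,L_h^*((1-\chi_{4R})u)}.
\end{align*}
The first term is $O(\theta^{2\gamma}\mathcal E)$ by \eqref{ereg}. In each of the other two, one function is supported in $B_{2R}$ and the other outside $B_{4R}$. By Lemma \ref{lem:op}(ii) and \eqref{shells}, both terms are $O(R^{-d-\beta}\cdot\mathcal E\cdot R^{d/2}\mathcal E^{1/2})=O(\theta\mathcal E)$. As $2\gamma<1$,
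\begin{equation}\label{comm}
|\jb{e,[L_h^*,\chi_R]u}|\lesssim\theta^{2\gamma}\mathcal E.
\end{equation}

\smallskip\noindent$\bullet$ \emph{Descent through the scales.}
Pair the first equation of \eqref{system} with $\chi_Ru\in H^s$. As $u$ vanishes $\nu$-almost everywhere, the second equation gives
\[
-\int\chi_Ru\,\di\nu_0=\jb{e,L_h^*(\chi_Ru)}=\int\chi_Rbe^2+\jb{\chi_{4R}e,\chi_R\zeta}+\jb{e,[L_h^*,\chi_R]u}.
\]
By \eqref{input}, \eqref{ereg} and \eqref{comm}, there is a constant $C_0\ge1$ such that, when $\theta\le1$,
\begin{equation}\label{step}
E(R)\le C_0\{(\Lambda/M)^{1/2}+\theta^{2\gamma}\}\,MR^a.
\end{equation}
Choose $M=\Lambda\max(64^a,4C_0^2)$. Since $\theta=M^{1/2}R^{(a-2\beta-d)/2}$, there is a dyadic $R_0$, depending only on $\Lambda$, $k$ and $a$, such that $C_0\theta^{2\gamma}\le1/2$ for $R\ge R_0$.

By \eqref{input}, the bound $E(R)\le MR^a$ holds for all $R>T/64$. By \eqref{step} and downward induction, it holds for all dyadic $R\ge R_0$. Since $E$ is nondecreasing, \eqref{out1} follows.

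Hypothesis \eqref{hyp} now holds for every dyadic $R$, with $M$ replaced by a larger constant depending on $\Lambda$. The bounds \eqref{ereg} and \eqref{ureg} did not require $\theta\le1$. Together with $\|u_1\|_{H^s}\lesssim\|u_1\|_1+\|u_1\|_\varpi$, they give \eqref{out2}. Finally, the integral in \eqref{out3} equals $R^{-\beta}\jb{e,(L_{hR}^*\psi)(\cdot/R)}$. Lemma \ref{lem:op}(iii) and \eqref{out1}, summed over shells as in \eqref{shells}, give the stated bound. \qed

\subsection{Proof of Proposition \ref{prop:direct}}

As in van de Geer's treatment of convex models \cite{vdG}, we work with the bounded functions
\[
g_\mu=\frac{k*\mu-f_0}{k*\mu+f_0}.
\]
Let $\mathcal G$ be the class of all of them, and let $g=g_{\hat\mu_n}$. Denote by $D_1,D_2,D_3$ the three terms on the left of \eqref{direct}. They are nonnegative, and $D_2=1-\Pn w_n$. We have
\[
2g=(1-w_n)+\frac{(1-w_n)^2}{1+w_n},\qquad 2P_0g=-D_1,\qquad P_0g^2\le D_1.
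\]
Hence
\begin{equation}\label{basic}
D_1+D_2+D_3=2(\Pn-P_0)g.
\end{equation}

\smallskip\noindent$\bullet$ \emph{Entropy.}
For $j\in\mathbb Z^d$ let $I_j=B(j,\sqrt d)$. The bounds on the derivatives of $\hat k$ show that the $l$th Littlewood--Paley block of $k$ has $L^1$ norm $O(2^{-l\beta})$. That is, $k$ lies in the Besov space $B^\beta_{1,\infty}$. We claim that
\[
\|k(\cdot-x)\|_{B^\beta_{1,\infty}(I_j)}\lesssim k(j-x)\qquad\text{for all }x\text{ and }j.
\]
For $|x-j|\le\sqrt d+1$ this follows from the positivity of $k$. Otherwise it follows from Assumption \ref{ass:k}(b) and \eqref{harnack}. Integrating over $x$, we see that the functions $\phi_\mu=k*\mu/(k*\mu)(j)$ lie in a fixed ball of $B^\beta_{1,\infty}(I_j)$. By \eqref{harnack}, they are also bounded above and away from zero on $I_j$.

Since $\beta>d$, this ball has $\eta$-entropy $O(\eta^{-d/\beta})$ in the supremum norm \cite[Section 3.3]{ET}. On $I_j$,
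\[
g_\mu=\frac{c\,\phi_\mu-(1-c)\phi_{\mu_0}}{c\,\phi_\mu+(1-c)\phi_{\mu_0}}\qquad\text{for some }c\in[0,1],
\]
which is a Lipschitz function of $(c,\phi_\mu)$. So the restrictions of $\mathcal G$ to $I_j$ satisfy the same entropy bound, uniformly in $j$. For $\eta\ge1$ they need only the bracket $[-1,1]$.

Use accuracy $\eta\jb j^{2\beta}$ on the unit cube centred at $j$. Both $\sum_j\jb j^{-2d}$ and $\sum_j\jb j^{4\beta}P_0(I_j)$ are finite, so
\[
\log N_{[\,]}(\eta,\mathcal G,L^2(P_0))\lesssim\eta^{-d/\beta}.
\]

\smallskip\noindent$\bullet$ \emph{Rate.}
The bracketing maximal inequality for bounded classes \cite[Lemma 3.4.2]{vdVW} now gives, for $\epsilon_n\le\delta\le2$,
\[
\E\sup_{P_0g_\mu^2<\delta^2}|(\Pn-P_0)g_\mu|\lesssim n^{-1/2}\delta^{1-d/(2\beta)}=\epsilon_n\delta\,(\epsilon_n/\delta)^{d/(2\beta)}.
\]
Summing over $\delta=2^l\epsilon_n$ shows that
\[
\sup_\mu\frac{|(\Pn-P_0)g_\mu|}{\epsilon_n^2+\epsilon_n(P_0g_\mu^2)^{1/2}}=\OP(1).
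\]
With \eqref{basic}, this proves \eqref{direct}. The stated consequences follow from the Cauchy--Schwarz inequality, the bound $f_n+f_0\le2\|k\|_\infty$, and $\Pn w_n\le1$.

\smallskip\noindent$\bullet$ \emph{Support.}
From $U_n(Y_i)\ge0$ we get $f_n(Y_i)\ge k(0)/n$. If $x$ is in the support of $\hat\mu_n$, then $U_n(x)=0$, so $k(Y_i-x)\ge k(0)/n$ for some $i$. Since $k$ decays faster than any power, $|x|\le\max_i|Y_i|+o(n^\delta)$. Since $Y_1$ has all moments, $\max_i|Y_i|=\oP(n^\delta)$. \qed

\subsection{Proofs of Theorem \ref{thm:local} and Corollary \ref{cor:cdf}}

Let $x$ be a regular point and $h=\rho(x)h_n$. The definition of $\rho$ is equivalent to
\begin{equation}\label{balance}
m(x)h^{\beta+d}=\{f_0(x)h^d/n\}^{1/2}.
\end{equation}
Choose $\tau\le1$ so small that $m/m(x)$ and $f_0/f_0(x)$ lie in $[2/3,3/2]$ on $B(x,4\tau)$. Put $\eta=\chi_{2\tau}(\cdot-x)$ and $T=\tau/h$.

For $t<\beta-d/2$ we have $\|f_n\|_{H^t}\le\|k\|_{H^t}$. Proposition \ref{prop:direct} and interpolation therefore give $\|f_n-f_0\|_\infty\to0$ in probability. We work on the event that $f_n/f_0(x)\in[1/2,2]$ on $B(x,4\tau)$, whose probability tends to one.

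\smallskip\noindent$\bullet$ \emph{Localization of the likelihood equations.}
We have $U_n(y)=\int k(z-y)\,\xi_n(\di z)$, where
\[
\xi_n(\di z)=\di z-\frac{\Pn(\di z)}{f_n(z)}=\frac{(f_n-f_0)(z)\,\di z-(\Pn-P_0)(\di z)}{f_n(z)}.
\]
Since $L_1^*k(z-\cdot)=\delta_z$, on $B(x,\tau)$ we have
\[
L_1^*\{\eta\,k(z-\cdot)\}=\delta_z+Q(\cdot,z),\qquad Q(\cdot,z)=-L_1^*\{(1-\eta)k(z-\cdot)\}.
\]
We claim that $|\partial_y^\alpha Q(y,z)|\le C_\alpha f_0(z)$ for $y\in B(x,\tau)$ and all $z$. For $|z-x|\le5$ this follows from Lemma \ref{lem:op}(ii), because $1-\eta$ vanishes on $B(x,2\tau)$ and $f_0$ is positive. For $|z-x|>5$, the point mass vanishes on $B(x,\tau)$, so $Q(\cdot,z)=L_1^*\{\eta\,k(z-\cdot)\}$ there. By Assumption \ref{ass:k}(b) and \eqref{harnack}, each derivative of $\eta\,k(z-\cdot)$ is $O(k(z-x))$, and $k(z-x)\lesssim f_0(z)$. This proves the claim.

It follows that
\begin{equation}\label{localU}
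L_1^*(\eta U_n)=\xi_n+Q_n\ \text{ on }B(x,\tau),\qquad Q_n(y)=\int Q(y,z)\,\xi_n(\di z).
\end{equation}
With the bounded function $\phi=\partial_y^\alpha Q(y,\cdot)/f_0$, we can write
\[
\partial^\alpha Q_n(y)=-(\Pn-P_0)\phi+\Pn\{\phi\,(1-w_n)\}.
\]
The first term has mean square $O(1/n)$, and the second is at most a multiple of $\Pn|1-w_n|$, uniformly in $y$. So every Sobolev norm of $Q_n$ on $B(x,\tau)$ is $\OP(\epsilon_n)$. Hence so is its $C^1$ norm.

\smallskip\noindent$\bullet$ \emph{Magnification.}
Write $\nu_n=\nu_{n,x}$, and let $\nu_{0,n}$ be obtained from $\mu_0$ as in \eqref{magnify}. Define
\begin{gather*}
e_n(z)=\frac{(f_n-f_0)(x+hz)}{m(x)h^\beta},\qquad
u_n(z)=\frac{f_0(x)\,(\eta U_n)(x+hz)}{m(x)h^{2\beta}},\qquad
b_n(z)=f_0(x)\,\frac{\eta}{f_n}(x+hz),\\
q_n(z)=\frac{f_0(x)\,Q_n(x+hz)}{m(x)h^\beta},\qquad
\mathbb W_n(B)=\frac{(\Pn-P_0)(x+hB)}{m(x)h^{\beta+d}}.
\end{gather*}
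Then $e_n,u_n\in H^s$ and $u_n\ge0$. By \eqref{kkt} and \eqref{localU},
\begin{equation}\label{systemn}
L_he_n=\nu_n-\nu_{0,n},\qquad L_h^*u_n=b_n(e_n-\mathbb W_n)+q_n\ \text{ on }B_T,\qquad\int u_n\,\di\nu_n=0.
\end{equation}

We check \eqref{input} for $\zeta=q_n-b_n\mathbb W_n$. Since $m$ is bounded below on the support of $\eta$, Proposition \ref{prop:direct} gives $\int(e_n^2+u_n)=\OP(h^{-d})$. On $B_T$, uniformly, $q_n=\OP(1)$ and $\nabla q_n=\OP(h)$.

Let $d/2<t<\beta-d/2$. The space $H^t$ is stable under composition with smooth functions that vanish at zero, and
\[
\|b\psi\|_{H^t}\lesssim(\|b\|_\infty+\|b\|_{\dot H^t})\|\psi\|_{H^t};
\]
see \cite[Chapter 2]{BCD}. Thus $\eta/f_n$ is bounded in $H^t$, and $\|b_n\|_{\dot H^t}\lesssim h^{t-d/2}$. Multiplication by $b_n$ is therefore uniformly bounded on $H^t$, and by duality on $H^{-t}$. Also $b_n\to1$ locally uniformly. Interpolating with some $t>s$, we get $\|(b_n-1)\psi\|_{H^s}\to0$ in probability for each $\psi\in C_c^\infty$.

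By \eqref{balance} and the boundedness of $f_0$, the Fourier transform of $\chi_R\mathbb W_n$ has mean square $O(R^d)$ at every frequency. Hence
\begin{equation}\label{noise}
\E\|\chi_R\mathbb W_n\|_{H^{-t}}^2\le C_tR^d\qquad\text{for every }t>d/2.
\end{equation}
As $a>d$, the sum of $R^{-a}\|\chi_R\mathbb W_n\|_{H^{-s}}^2$ over dyadic $R$ has bounded mean. The same is true for white noise. We conclude that Theorem \ref{thm:inv} applies to \eqref{systemn}, with a random $\Lambda_n=\OP(1)$.

\smallskip\noindent$\bullet$ \emph{Passage to the limit.}
Since $nh^d\to\infty$, Lindeberg's theorem and \eqref{noise} with $t<s$ show that $\mathbb W_n$ converges in law to $\mathbb W$ in $H^{-s}_{\rm loc}$. The noises attached to distinct points converge jointly to independent limits, because their covariances tend to zero.

By \eqref{out2}, the sequences $e_n$ and $u_n$ are tight for locally uniform convergence. By \eqref{out3}, the sequence $\nu_n$ is tight. Pass to a subsequence along which
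\[
(\nu_n,e_n,u_n,\mathbb W_n,q_n(0),\Lambda_n)\longrightarrow(\nu,e,u,\mathbb W,q,\Lambda)
\]
in law, and use a Skorokhod representation to make the convergence almost sure.

The limit satisfies $\nu\ge0$, $u\ge0$, $\int u\,\di\nu=0$ and \eqref{out1}. By \eqref{out2}, $\int_{B_R}u^2=O(R^{2a})$. Since $a<\beta$, the growth condition in \eqref{limit} holds.

For $\psi\in C_c^\infty$, the functions $L_h\psi$ and $L_h^*\psi$ converge pointwise as $h\to0$, and they are $O(\jb z^{-d-\beta})$ uniformly in $h$. By \eqref{out1}, the tails of their integrals against $u_n$ and $e_n$ are uniformly small. Also $\nu_{0,n}\to\Leb$. So \eqref{systemn} gives, almost surely for all $\psi\in C_c^\infty$,
\begin{equation}\label{twoeq}
\jb{e,L_0^*\psi}=\jb{\nu-\Leb,\psi},\qquad\jb{u,L_0\psi}=\jb{e-\mathbb W+q,\psi}.
\end{equation}

The second identity extends to $\psi$ in the class $\mathcal T$ of Lemma \ref{lem:op}. To see this, apply it to $\chi_R\psi$ and let $R\to\infty$, using parts (ii) and (iii) of that lemma and the growth bounds on $u$, $e$ and $\mathbb W$. In particular, we may replace $\psi$ by $L_0^*\psi$. This function has integral zero because $\lambda(0)=0$, so the constant $q$ disappears. Combining the result with the first identity gives $\mathcal Au=\nu-\Leb-\mathcal N$. Hence $(\nu,u)$ solves \eqref{limit}. The first identity in \eqref{twoeq} and \eqref{out1} give \eqref{rigid}, exactly as they gave \eqref{out3}.

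\smallskip\noindent$\bullet$ \emph{Identification of the limit.}
Suppose that $(\nu,u)$ and $(\nu',u')$ solve \eqref{limit} for the same $\mathcal N$. Then $v=u-u'$ satisfies
\[
\mathcal Av=\nu-\nu',\qquad v\,\mathcal Av=-u\nu'-u'\nu\le0.
\]
Lemma \ref{lem:liouville} gives $\nu=\nu'$. So $\nu=\Phi(\mathcal N)$ for a deterministic map $\Phi$, defined wherever a solution exists.

The triples $(\mathcal N,\nu,u)$ satisfying \eqref{limit} form a Borel set in a product of Polish spaces, with $\mathcal N\in H^{-s-\beta}_{\rm loc}$. Preimages of Borel sets under $\Phi$ are therefore analytic, and $\Phi$ is universally measurable. The preceding steps, applied to any $\mu_0$ that has a regular point, show that $\Phi(\mathcal N)$ is almost surely defined.

Problem \eqref{limit} is invariant under translations. It is also invariant under $z\mapsto-z$, because $|\lambda|$ is even. By uniqueness, $\Phi$ commutes with these maps. The field $\mathcal N$ is stationary, ergodic and symmetric in law, so $\nu$ is too. Both $\Phi$ and the law of $\mathcal N$ depend only on $|\lambda|$. If $\nu=\Leb$, then $u=0$ and so $\mathcal N=0$, an event of probability zero. This proves (i).

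For (ii), carry out the passage to the limit at $x_1,\dots,x_l$ simultaneously. Every subsequential limit is $(\Phi(L_0\mathbb W^{(1)}),\dots,\Phi(L_0\mathbb W^{(l)}))$, with independent white noises. \qed

\begin{proof}[Proof of Corollary \ref{cor:cdf}]
Let $\sigma_n=\nu_n-\nu_{0,n}$ and fix a dyadic $R$. Then
\[
\frac{F_n(x)-F_0(x)}{m(x)h}=\int\{1_{z\le0}-\bar K(z/R)\}\,\sigma_n(\di z)+\int\bar K(z/R)\,\sigma_n(\di z).
\]
By stationarity, $\nu$ almost surely has no atom at zero. So the first term converges in law to the same integral against $\nu-\Leb$.

Let $R'$ be the largest dyadic number not exceeding $1/h$. Apply \eqref{out3} with $\psi=\bar K-\bar K(\cdot/2)$ at the dyadic scales from $R$ to $R'$. This shows that replacing $R$ by $R'$ changes the second term by $O(C_{\Lambda_n}R^{(a+1)/2-\beta})$. After the replacement, that term equals $\{m(x)h\}^{-1}K_{R'h}*(F_n-F_0)(x)$. This convolution equals the convolution of $L_1K_{R'h}$, which has bounded $L^1$ norm, with $\int_{-\infty}^{\,\cdot}(f_n-f_0)$. The term is therefore $\OP(\epsilon_n/h)=\oP(1)$. Let $n\to\infty$ and then $R\to\infty$.
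\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:loss}}

\noindent$\bullet$ \emph{Large scales.}
For $\ell\le1$ we have $K_\ell*(\hat\mu_n-\mu_0)=(L_1K_\ell)*(f_n-f_0)$. Lemma \ref{lem:op} then gives
\begin{equation}\label{L1inv}
\|K_\ell*(\hat\mu_n-\mu_0)\|_1\lesssim\ell^{-\beta}\|f_n-f_0\|_1.
\end{equation}
We turn this into a $W_p$ bound by a smooth version of the dyadic coupling of \cite{DSS}. Let $J$ be the largest integer with $2^J\ell\le1$. Put
\[
\sigma_0=K_\ell*K_\ell*(\hat\mu_n-\mu_0),\qquad\sigma_j=K_{2^j\ell}*\sigma_{j-1},\qquad t_j=W_p(\sigma_j^+,\sigma_j^-).
\]
Convolution with $K_{2^j\ell}$ moves mass by at most $2^j\ell$. The triangle inequality and the second part of \eqref{Wfacts} give
\[
t_{j-1}\le2^{j+1}\ell\,\|\sigma_{j-1}\|_1^{1/p}+t_j.
\]
By \eqref{L1inv}, $\|\sigma_j\|_1\lesssim(2^j\ell)^{-\beta}\|f_n-f_0\|_1$ for $j\le J$. Since $p<\beta$, the resulting geometric series is dominated by its first term.

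For the last term, use $t_J^p\lesssim\int|y|^p|\sigma_J|$. The support bound in Proposition \ref{prop:direct} and Assumption \ref{ass:mu} show that this is $\OP(n^{p\delta}\epsilon_n)$ for every $\delta>0$. It is therefore $\oP(h_n^p)$. Taking $\ell=Ah_n$ with a fixed $A\ge1$, we obtain
\begin{equation}\label{large}
h_n^{-p}W_p^p(K_\ell*K_\ell*\hat\mu_n,\,K_\ell*K_\ell*\mu_0)\le CA^{p-\beta}X_n+\oP(1),
\end{equation}
where $X_n=\|f_n-f_0\|_1/\epsilon_n=\OP(1)$ and $C$ does not depend on $A$. The case $A=1$ gives $W_p(\hat\mu_n,\mu_0)=\OP(h_n)$.

\smallskip\noindent$\bullet$ \emph{A law of large numbers.}
From now on $\mu_0$ has an almost everywhere continuous density. Let $\mathcal O$ be the set of points where $m$ is continuous and positive, so that $\mu_0(\mathcal O)=1$. Let $G(x,\cdot)$ be vaguely continuous, measurable in $x$, and bounded by an integrable function of $x$. Then
\begin{equation}\label{lln}
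\int_{\mathcal O}G(x,\nu_{n,x})\,\di x\longrightarrow\int_{\mathcal O}\E G(x,\nu)\,\di x\qquad\text{in }L^2.
\end{equation}
Indeed, the mean converges and the variance tends to zero, by Theorem \ref{thm:local}(ii) with $l=1,2$ and dominated convergence.

\smallskip\noindent$\bullet$ \emph{Lower bound.}
Let $M<\infty$, and suppose that along a subsequence the events
\[
\Omega_n=\{W_p^p(\hat\mu_n,\mu_0)\le Mh_n^p\}
\]
have probabilities bounded away from zero. We show that
\begin{equation}\label{lowerclaim}
M\ge\mathsf c_p\int m\rho^p.
\end{equation}

Let $\pi_n$ be a measurably chosen optimal coupling of $\hat\mu_n$ and $\mu_0$ \cite[Corollary 5.22]{Villani}. Put $\pi_{n,x}(B)=h_n^{-d}\pi_n((x,x)+h_nB)$. Fix a bounded Borel set $D\subset\mathcal O$ with $|D|>0$. Draw the sample conditionally on $\Omega_n$, and draw $\mathsf x$ independently and uniformly from $D$. By Fubini's theorem, for every bounded $B\subset\R^d$,
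\begin{equation}\label{fubini}
\E\,\pi_{n,\mathsf x}(\R^d\times B)\le\frac{|B|}{|D|},\qquad
\E\int_{\R^d\times B}|z-y|^p\,\di\pi_{n,\mathsf x}\le\frac{M|B|}{|D|}.
\end{equation}
The same bounds hold with $B\times\R^d$ in place of $\R^d\times B$.

The first bound gives a further subsequence along which $(\mathsf x,\pi_{n,\mathsf x})$ converges in law to a pair $(\mathsf x,\pi)$. By the second bound, the pairs with one coordinate in $B$ and $|z-y|>R$ carry expected mass $O(R^{-p})$, uniformly in $n$. So the marginals of $\pi_{n,\mathsf x}$ converge to those of $\pi$.

The second marginal of $\pi$ is thus $m(\mathsf x)\Leb$. The limit in \eqref{lln} is deterministic, so it is unaffected by conditioning on $\Omega_n$. Hence, given $\mathsf x=x$, the first marginal of $\pi$ is distributed as $m(x)\rho(x)^d\nu(\cdot/\rho(x))$.

A diagonal shift of $\pi_{n,\mathsf x}$ by a fixed vector amounts to moving $\mathsf x$ by $O(h_n)$. This changes the law of $\mathsf x$ by $o(1)$ in total variation. So, for almost every $x$, the law of $\pi$ given $\mathsf x=x$ is shift invariant. After dilation by $1/\rho(x)$ and division by $m(x)\rho(x)^d$, it is the law of a stationary coupling. By \eqref{cp}, the conditional mean cost of $\pi$ per unit volume is at least $\mathsf c_pm(x)\rho(x)^p$.

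Lower semicontinuity in \eqref{fubini}, with $B=(0,1)^d$, now gives $\mathsf c_p\int_Dm\rho^p\le M$. Letting $D$ increase to $\mathcal O$ proves \eqref{lowerclaim}. This is the lower bound in \eqref{main}.

Since $W_p(\hat\mu_n,\mu_0)=\OP(h_n)$, some finite $M$ has the property assumed above. Hence stationary couplings exist and $\mathsf c_p<\infty$. By \eqref{mtp} below, $\nu$ has intensity one, and for every $\psi\in C_c^\infty$
\[
\E|\jb{\nu-\Leb,\psi}|\le\|\nabla\psi\|_1\,\mathsf c_p^{1/p}.
\]
As $\nu\ne\Leb$ almost surely, $\mathsf c_p>0$.

\smallskip\noindent$\bullet$ \emph{Upper bound.}
For a Radon measure $\alpha$ and $S>0$, define the local cost
\begin{equation}\label{localcost}
\mathcal W_S(\alpha)=W_p^p\big(K_S\,\alpha,\ \kappa K_S\,\Leb\big),\qquad\kappa=\int K_S\,\di\alpha.
\end{equation}
Here $K_S\,\alpha$ is the measure with density $K_S$ with respect to $\alpha$. The functional $\mathcal W_S$ is vaguely continuous, vanishes at $\Leb$, and is at most $(2S)^p\kappa$.

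Let $\ell=Ah_n$. We have
\[
\hat\mu_n=\int K_\ell(\cdot-x)\,\hat\mu_n\,\di x,\qquad
K_\ell*K_\ell*\hat\mu_n=\int(K_\ell*\hat\mu_n)(x)\,K_\ell(\cdot-x)\,\di x.
\]
For each $x$ the two integrands have the same mass. Let $h_n^pZ_n(x)$ be the $p$th power of their $W_p$ distance. Then $Z_n\le(2A)^pK_\ell*\hat\mu_n$ everywhere, and $Z_n(x)=m(x)\rho(x)^p\,\mathcal W_{A/\rho(x)}(\nu_{n,x})$ for $x\in\mathcal O$. By \eqref{Wfacts},
\[
h_n^{-p}W_p^p(\hat\mu_n,K_\ell*K_\ell*\hat\mu_n)\le\int Z_n
\le\int_{\mathcal O}\min\{Z_n,(2A)^pm\}+(2A)^p\|K_\ell*\hat\mu_n-m\|_1.
\]
Apply \eqref{lln} to the first term. For the second, use \eqref{L1inv} and $\|K_\ell*m-m\|_1\to0$. The result is
\begin{equation}\label{small}
h_n^{-p}W_p^p(\hat\mu_n,K_\ell*K_\ell*\hat\mu_n)\le I(A)+CA^{p-\beta}X_n+\oP(1),\qquad
I(A)=\int_{\mathcal O}m\rho^p\,\E\mathcal W_{A/\rho}(\nu).
\end{equation}
The same argument applies to $\mu_0$, whose magnifications converge to $\Leb$. It gives $W_p(\mu_0,K_\ell*K_\ell*\mu_0)=o(h_n)$. Combining this with \eqref{large} and \eqref{small}, for each fixed $A$,
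\[
h_n^{-1}W_p(\hat\mu_n,\mu_0)\le I(A)^{1/p}+C(A^{p-\beta}X_n)^{1/p}+\oP(1).
\]
By Lemma \ref{lem:transport}, $\limsup_{S\to\infty}\E\mathcal W_S(\nu)\le\mathsf c_p$. Since also $\E\mathcal W_S(\nu)\le(2S)^p$, these expectations are bounded over all $S>0$. Fatou's lemma gives $\limsup_{A\to\infty}I(A)\le\mathsf c_p\int m\rho^p$. Letting $A\to\infty$ completes the proof of \eqref{main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:loss}]
By \eqref{L1inv}, $\|K_{\ell_n}*\hat\mu_n-m\|_1\to0$ in probability. We also have $\|\sqrt{f_n}-\sqrt{f_0}\|_1\to0$ in probability. On $B_{2n^\delta}$, for small $\delta$, this follows from Proposition \ref{prop:direct} and the Cauchy--Schwarz inequality. Outside that ball, with probability tending to one, $f_n(y)\le\sup_{|z|\ge|y|/2}k(z)$, and the square root of this bound is integrable. By H\"older's inequality, the map $(g_1,g_2)\mapsto\int g_1^{1-2p\gamma}g_2^{2p\gamma}$ is continuous on pairs of nonnegative $L^1$ functions. The claim now follows from \eqref{main}.
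\end{proof}

\section{Final remarks}\label{sec:final}

We have shown that, near each regular point, the NPMLE is asymptotically a rescaled copy of one random measure. Its Wasserstein loss is the sum of the costs of transporting these copies to Lebesgue measure. The mixing distribution enters only through its density and the local scale $\rho(x)n^{-1/(2\beta+d)}$.

Several questions are not settled here.
\begin{itemize}
\item The constant $\mathsf c_p$ is characterized by \eqref{limit} and \eqref{cp}, but we have no closed form for it. We also have no limit law for the fluctuations of the loss.
\item The restriction $p<\beta$ is used to discard transport over long distances. We do not know the largest range of $p$ for which \eqref{main} holds.
\item For $d\ge2$, products of univariate ordinary smooth densities do not satisfy Assumption \ref{ass:k}. Their Fourier transforms decay more slowly along the axes than in other directions, and Theorem \ref{thm:inv} does not apply to them.
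\item Theorem \ref{thm:inv} uses the exact likelihood equations. A version for posterior draws would be the natural route to exact constants for the Bayesian procedures of \cite{GvdV,RS}.
\end{itemize}

\appendix

\section{Lemma for Theorem \ref{thm:inv} on the inverse operators}

Let $\mathcal T$ be the space of smooth functions $\psi$ for which all the seminorms $\sup_z\jb z^{d+\beta}|\partial^\alpha\psi(z)|$ are finite.

\begin{lem}\label{lem:op}
The following statements hold for $L_h$ and for $L_h^*$, with constants independent of $h\in[0,1]$ and of $S$.
\begin{itemize}
\item[(i)] For $t\ne0$, $|\lambda_h(t)|\asymp(h+|t|)^\beta$ and $|\partial^\alpha\lambda_h(t)|\lesssim(h+|t|)^{\beta-|\alpha|}$. If $S>0$ and $hS\le1$, then $L_h\{\psi(\cdot/S)\}=S^{-\beta}(L_{hS}\psi)(\cdot/S)$.
\item[(ii)] Off the origin, the convolution kernel of $L_h$ is smooth, and its derivatives of order $j$ are $O(|z|^{-d-\beta-j})$.
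\item[(iii)] $L_h$ maps bounded subsets of $\mathcal T$ into bounded subsets of $\mathcal T$.
\item[(iv)] If $S\ge1$ and $hS\le1$, there are functions $\varphi$ and $\omega$ such that $v=\varphi*v+\omega*L_hv$ for all $v\in L^2$. The function $\omega$ is supported in $B_S$, and
\[
|\hat\omega(t)|\lesssim(S^{-1}+|t|)^{-\beta},\qquad|\partial^\alpha\varphi(z)|\lesssim S^{-d-|\alpha|}\jb{z/S}^{-d-\beta}.
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) For $h>0$, the upper bounds and the scaling relation are immediate from Assumption \ref{ass:k}(a). By the Arzel\`a--Ascoli theorem, $\lambda_h\to\lambda$ with all derivatives, locally uniformly off the origin. This covers $h=0$. It also gives $|r(t)|\gtrsim|t|^\beta$ for large $|t|$. Since $|r|\ge1$ everywhere, the lower bound follows.

(ii) For $h=1$ this is the standard kernel estimate for a symbol of order $\beta$ \cite[Chapter VI, Section 4]{Stein}. The estimate is invariant under the scaling that produces $L_h$. For $h=0$ it follows from homogeneity.

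(iii) Split the kernel using the cutoff $\chi$. The inner part is a distribution supported in $B_2$ whose Fourier transform is $O(\jb t^\beta)$. Its convolution with $\psi$ at $z$ is therefore bounded by finitely many derivatives of $\psi$ on $B(z,3)$. The outer part is $O(\jb z^{-d-\beta})$, and $\jb\cdot^{-d-\beta}*\jb\cdot^{-d-\beta}\lesssim\jb\cdot^{-d-\beta}$. Finally, $L_h$ commutes with derivatives.

(iv) By scaling we may take $S=1$. Let $\hat\omega_0=(1-\chi)/\lambda_h$. By (i), this is a symbol of order $-\beta$, uniformly in $h$. Put $\omega=\chi(2\,\cdot)\,\omega_0$. The remainder $\omega_0-\omega$ lies in a bounded set of Schwartz functions, which gives the bound on $\hat\omega$. Let $\varphi$ be the sum of $L_h(\omega_0-\omega)$ and the inverse Fourier transform of $\chi$. Then $\hat\varphi+\lambda_h\hat\omega=1$, and (iii) gives the bounds on $\varphi$.
\end{proof}

\section{Lemma for Theorem \ref{thm:local} on uniqueness}

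\begin{lem}\label{lem:liouville}
Let $v$ be continuous, with $\|v\|_\circ^2:=\int v^2\jb z^{-2\beta}\di z<\infty$. Suppose that $\mathcal Av$ is a signed Radon measure and that the measure $v\,\mathcal Av$ is nonpositive. Then $\mathcal Av=0$.
\end{lem}

\begin{proof}
Let $\psi,\psi'\in C_c^\infty$, with $\psi'=1$ on a neighbourhood of the support of $\psi$. Then
\begin{equation}\label{Aloc}
\mathcal A(\psi v)=\psi\,\mathcal Av+[\mathcal A,\psi](\psi'v)-\psi\,\mathcal A((1-\psi')v).
\end{equation}
The first term on the right is a finite measure, so it lies in $H^{-\beta}$. The last term has $L^2$ norm $O(\|v\|_\circ)$, because the kernel of $\mathcal A$ is $O(|z|^{-d-2\beta})$ off the origin. For the middle term, the bound
\[
\big||\lambda(t)|^2-|\lambda(t')|^2\big|\lesssim|t-t'|\,(|t'|+|t-t'|)^{2\beta-1}
\]
and Young's inequality show that $[\mathcal A,\psi]$ maps $H^l$ into $H^{l-2\beta+1}$ for every real $l$. Since $|\lambda|^2\asymp|t|^{2\beta}$, it follows that $v\in H^l_{\rm loc}$ implies $v\in H_{\rm loc}^{\min(l+1,\beta)}$. Starting from $l=0$, we get $v\in H^\beta_{\rm loc}$.

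Choose cutoffs $\psi_0=\chi,\psi_1,\psi_2,\dots$ with values in $[0,1]$ and supports in $B_4$. We require that $\psi_{j+1}=1$ within distance $2^{-j-2}$ of the support of $\psi_j$, and that the derivatives of order $l$ of $\psi_j$ are $O(2^{jl})$. For $(\psi,\psi')=(\psi_j,\psi_{j+1})$, the constants in the bounds above are $O(2^{jN})$ for some fixed $N$.

Put $y_j=\|\psi_jv\|_{H^\beta}$ and pair \eqref{Aloc} with $\psi_jv$. The first term on the right contributes $\int\psi_j^2v\,\di(\mathcal Av)\le0$. Moreover, $y_j^2\lesssim\|\psi_jv\|_2^2+\jb{\mathcal A(\psi_jv),\psi_jv}$. Hence, for every $\delta>0$,
\[
y_j\le C2^{jN}\big(\|\psi_{j+1}v\|_{H^{\beta-1}}+\|v\|_\circ\big)\le\delta y_{j+1}+C_\delta2^{jN\beta}\|v\|_\circ.
\]
The second step interpolates $H^{\beta-1}$ between $L^2$ and $H^\beta$. Since $v\in H^\beta_{\rm loc}$, we also have $y_j=O(2^{jN})$ if $N$ is large enough. Iterating with $\delta=2^{-N\beta-1}$ gives
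\begin{equation}\label{cacc}
\|\chi v\|_{H^\beta}\le C\|v\|_\circ,
\end{equation}
with $C$ independent of $v$.

The operator $\mathcal A$ is homogeneous, so \eqref{cacc} applies to $v_R=R^{d/2-\beta}v(R\,\cdot)$. By dominated convergence, as $R\to\infty$,
\[
\|\chi_Rv\|_{\dot H^\beta}^2=\|\chi v_R\|_{\dot H^\beta}^2\lesssim\|v_R\|_\circ^2=\int\frac{v(z)^2}{(R^2+|z|^2)^\beta}\,\di z\longrightarrow0.
\]
For $\psi\in C_c^\infty$ we conclude that
\[
|\jb{v,\mathcal A\psi}|=\lim_{R\to\infty}|\jb{\chi_Rv,\mathcal A\psi}|\lesssim\lim_{R\to\infty}\|\chi_Rv\|_{\dot H^\beta}\|\psi\|_{\dot H^\beta}=0.\qedhere
\]
\end{proof}

\section{Lemma for Theorem \ref{thm:main} on stationary transport}

Let $\pi$ be a stationary coupling. Its mean measure is invariant under diagonal shifts and has second marginal $\Leb$. So there is a random vector $V$, the typical displacement, such that for all measurable $G\ge0$
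\begin{equation}\label{mtp}
\E\int G(z,y)\,\pi(\di z,\di y)=\int\E G(y+V,y)\,\di y=\int\E G(z,z-V)\,\di z.
\end{equation}
The cost of $\pi$ in \eqref{cp} is $\E|V|^p$. A coupling with a net drift cannot be confined to a bounded region at negligible extra cost. The reflection symmetry of $\nu$ lets us remove the drift.

\begin{lem}\label{lem:transport}
The local cost \eqref{localcost} satisfies $\limsup_{S\to\infty}\E\mathcal W_S(\nu)\le\mathsf c_p$.
\end{lem}

\begin{proof}
Let $\pi$ be a stationary coupling of finite cost, with first marginal $\nu$. Put $\Pi(\nu)=\E[\pi\mid\nu]$, and let $\iota$ denote reflection in the origin. Replace $\pi$ by $\{\Pi(\nu)+\iota\Pi(\iota\nu)\}/2$. By Theorem \ref{thm:local}(i), this is a stationary coupling with the same cost and with $\E V=0$. It is a shift-equivariant function of $\nu$, so it is ergodic.

Write $\pi(\di z,\di y)=\pi_y(\di z)\,\di y$. Then
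\[
v(y)=\int(z-y)\,\pi_y(\di z)
\]
is a stationary ergodic field with mean zero and finite $p$th moment. Let $p'\in(1,\infty]$ be the conjugate exponent of $p$. We use two properties of $K$: the function $K^{1/p}$ is Lipschitz, and $|\nabla K|+|\nabla^2K|\lesssim K^{1/p'}$ on $B_1$.

\smallskip\noindent$\bullet$ \emph{Transport along $\pi$.}
Call a pair $(z,y)$ \emph{good} if $K(z/S)\le2K(y/S)$, and \emph{bad} otherwise. The Lipschitz property shows that a bad pair satisfies
\begin{equation}\label{bad}
K(z/S)^{1/p}\le C|z-y|/S.
\end{equation}
The measure $K_S(z)\pi(\di z,\di y)$ has first marginal $K_S\nu$. Let $\mathfrak b$ be the mass it gives to bad pairs. By \eqref{mtp}, \eqref{bad} and dominated convergence,
\[
S^p\,\E\mathfrak b\lesssim\int_{B_1}\E\big[|V|^p;\ C|V|\ge SK(z)^{1/p}\big]\,\di z\longrightarrow0.
\]
Move the mass of each good pair from $z$ to $y$, and spread the mass of the bad pairs in proportion to $K_S$. This carries $K_S\nu$ to a measure $\alpha$ on $B_S$ of mass $\kappa=\int K_S\,\di\nu$, and
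\[
\E W_p^p(K_S\nu,\alpha)\le\E|V|^p+(2S)^p\,\E\mathfrak b=\E|V|^p+o(1).
\]
By the triangle inequality, it remains to prove that $\E W_p^p(\alpha,\kappa K_S)\to0$.

\smallskip\noindent$\bullet$ \emph{Reduction to a negative norm.}
After dilation by $1/S$, the measure $\alpha$ has density $\tilde\alpha=(1+\mathfrak b)K+g_S/S$, where
\[
g_S(y)=S\Big\{\int_{(z,Sy)\text{ good}}K(z/S)\,\pi_{Sy}(\di z)-K(y)\Big\}.
\]
The function $g_S$ vanishes outside $B_1$. We have $\kappa=1+\mathfrak b+S^{-1}\int g_S$, and so $\tilde\alpha-\kappa K=S^{-1}(g_S-K\int g_S)$. Define
\[
\|g\|_-=\Big|\int g\Big|+\sup\Big\{\int g\phi:\ \phi\in C^1(\R^d),\ \int\phi K=0,\ \|\nabla\phi\|_{L^{p'}(K)}\le1\Big\}.
\]
The Poincar\'e inequality for radially decreasing weights on a ball \cite{DK} gives $\|\phi\|_{L^{p'}(K)}\le C$ for these $\phi$; for $p'=\infty$ this is obvious. Hence
\begin{equation}\label{poincare}
\|g\|_-\lesssim\|K^{-1/p'}g\|_{L^p(B_1)}.
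\end{equation}
We claim that
\begin{equation}\label{linear}
W_p^p(\alpha,\kappa K_S)=S^pW_p^p(\tilde\alpha,\kappa K)\lesssim\|g_S\|_-^p.
\end{equation}
If $\kappa<1/2$, then $|\int g_S|>S/2$, and the trivial bound $(2S)^p$ suffices. Let $\kappa\ge1/2$. For $p=1$ the claim is Kantorovich duality. For $p>1$ we argue as in \cite{Peyre}. The Hahn--Banach theorem gives a vector field $F$, vanishing outside $B_1$, with
\[
\tilde\alpha-\kappa K=-\operatorname{div}F,\qquad\int_{B_1}|F|^pK^{1-p}\le S^{-p}\|g_S\|_-^p.
\]
The path $\alpha_t=(1-t)\kappa K+t\tilde\alpha$ solves the continuity equation with velocity $F/\alpha_t$, and $\alpha_t\ge(1-t)K/2$. Its $W_p$ length is at most $\int_0^1(\int|F|^p\alpha_t^{1-p})^{1/p}\,\di t$ \cite[Theorem 8.3.1]{AGS}. Since $\int_0^1(1-t)^{1/p-1}\,\di t=p$, the claim follows.

\smallskip\noindent$\bullet$ \emph{Linearization.}
For $y\in B_1$ and $c\in\R^d$, put
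\[
G_S(y,c)=S\big\{K(y+c/S)\,1_{\{K(y+c/S)\le2K(y)\}}-K(y)\big\}-\nabla K(y)\cdot c.
\]
Then $G_S\to0$ pointwise as $S\to\infty$, and $|G_S(y,c)|\lesssim K(y)^{1/p'}|c|$. When the indicator equals one, the latter bound follows from the Lipschitz property of $K^{1/p}$. When it vanishes, it follows from \eqref{bad}. Also
\[
g_S(y)-\nabla K(y)\cdot v(Sy)=\int G_S(y,z-Sy)\,\pi_{Sy}(\di z).
\]
By \eqref{poincare}, Jensen's inequality, \eqref{mtp} and dominated convergence,
\begin{equation}\label{lin2}
\E\|g_S-\nabla K\cdot v(S\,\cdot)\|_-^p\lesssim\int_{B_1}\E\big|K(y)^{-1/p'}G_S(y,V)\big|^p\,\di y\longrightarrow0.
\end{equation}

\smallskip\noindent$\bullet$ \emph{Averaging.}
Split $v=K_A*v+(v-K_A*v)$. By \eqref{poincare} and stationarity,
\[
\E\|\nabla K\cdot(K_A*v)(S\,\cdot)\|_-^p\lesssim\E|K_A*v(0)|^p,
\]
uniformly in $S$. The right side tends to zero as $A\to\infty$, by the $L^p$ ergodic theorem.

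Each coordinate of the second part is a divergence. Namely, $v_i-K_A*v_i=\operatorname{div}\Xi_i$, where
\[
\Xi_i(y)=\int_0^1\!\!\int z\,K_A(z)\,v_i(y-tz)\,\di z\,\di t
\]
is a stationary field with finite $p$th moment. Integration by parts gives
\[
\int\phi\,\partial_iK\,(\operatorname{div}\Xi_i)(Sy)\,\di y=-S^{-1}\int\nabla(\phi\,\partial_iK)\cdot\Xi_i(Sy)\,\di y.
\]
For $\phi=1$, and for every $\phi$ in the definition of $\|\cdot\|_-$, the function $\nabla(\phi\,\partial_iK)$ is bounded in $L^{p'}(B_1)$ by a constant. So, for fixed $A$,
\[
\E\|\nabla K\cdot(v-K_A*v)(S\,\cdot)\|_-^p=O(S^{-p}).
\]
Letting $S\to\infty$ and then $A\to\infty$, and using \eqref{lin2}, we get $\E\|g_S\|_-^p\to0$. By \eqref{linear}, $\limsup_{S\to\infty}\E\mathcal W_S(\nu)\le\E|V|^p$. Taking the infimum over $\pi$ proves the lemma.
\end{proof}

\end{document}
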